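# CHIRAL DIFFERENTIAL OPERATORS IN HIGHER DIMENSIONS: THE RADON TRANSFORM AND THE DETERMINANTAL ANOMALY

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

**(0.1)** Let $X$ be a smooth complex algebraic variety. The chiral de Rham complex of $X$ is a sheaf of vertex algebras which always exists [MSV]. Its bosonic counterparts, the sheaves of chiral differential operators (CDO), form a gerbe whose class is $\mathrm{ch}_2(X)$, see [GMS], [BD, 3.9]. Kapranov and Vasserot explained both facts by the geometry of formal loops [KV1], [KV4]. In [KV3] they showed that the factorizing functions on the loop space are the Radon transforms of closed 2-forms, and that their exponentials are the automorphisms of a CDO.

These are statements about chiral algebras on a curve. Francis and Gaitsgory [FG] defined chiral algebras on a smooth variety $M$ of any dimension $d$. Hennion [He] constructed formal loop spaces of dimension $d$. He raised the problem of finding the corresponding CDO, whose existence should be governed by a determinantal anomaly. In this paper we construct and classify these algebras for all $M$ and $X$. We also construct the chiral de Rham complex in every dimension.

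**(0.2)** Let $J$ be the scheme of infinite jets of maps $M\to X$. Let $A$ be its algebra of functions and $\Theta$ its Lie\* algebroid of vector fields. Then $G=\mathrm{Sym}_A(\Theta[1])$ is the algebra of functions on jets of a shifted cotangent bundle of $X$. It carries a Poisson bracket $\pi$. A *CDO on $X$ over $M$* is a sheaf on $X$ of filtered chiral algebras on $M$ with associated graded $(G,\pi)$, see (2.3.1). For $d=1$ this is the usual notion. Put
$$\alpha(M,X)=\sum_{k=1}^{d+1}\mathrm{Td}_{d+1-k}(M)\otimes \mathrm{ch}_k(X).$$

**(0.2.1) Theorem.** *Let $M$, $X$ be smooth varieties, $\dim M=d\ge1$. The following are equivalent:*

*(i) There exists a CDO on $X$ over $M$.*

*(ii) The class $\alpha(M,X)$ vanishes in $H^{2d+2}(M\times X,\mathbb C)$.*

The classification uses the ideal $\mathcal C$ of contact forms in the de Rham complex of $J$. A form of degree $>d$ on $M\times X$ pulls back to a contact form. This defines a morphism $\tau:\Omega^{\ge d+1}_{M\times X}\to\mathcal C$, which we call the *Radon transform*. For $d=1$ it takes a closed 2-form on $X$ to the first variation of its action functional.

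**(0.2.2) Theorem.** *The space of CDO on $X$ over $M$ is the space of trivializations of a canonical cocycle whose class is $\pm\tau(\alpha(M,X))\in H^{2d+2}(M\times X,\mathcal C)$. If it is nonempty, its components form a torsor under $H^{2d+1}(M\times X,\mathcal C)$, and its $i$-th homotopy group is $H^{2d+1-i}(M\times X,\mathcal C)$.*

Let $\Pi TX$ be the odd tangent bundle. Its functions are the forms on $X$. The supergroup $H=\mathrm{Aut}(\mathbb A^{0|1})$ acts on it, through the degree of forms and the de Rham differential.

**(0.2.3) Theorem.** *For all $M$ and $X$, the space of $H$-equivariant CDO on $\Pi TX$ over $M$ is contractible. The total complex of the resulting algebra $\Omega^{ch}_{M,X}$ is quasi-isomorphic to $\mathcal O_M\boxtimes\Omega_X^\bullet$.*

**(0.3)** The functions considered in [KV3] are invariant under reparametrizations. The analogous requirement here is naturality in all smooth families of $d$-folds $M$. Denote the resulting cohomology by $H^\bullet_{nat}(X,\mathcal C)$, see (3.3). Let $R_j$ be the space of polynomials of degree $j$ in the Chern classes of $M$, where $\deg c_i=i$.

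**(0.3.1) Theorem.** *(a) The Radon transform is an isomorphism*
$$\bigoplus_{j=0}^d R_j\otimes H^{i-2j}(X,\Omega_X^{\ge d+1-j})\ \xrightarrow{\ \sim\ }\ H^i_{nat}(X,\mathcal C).$$

*(b) A CDO on $X$ which is natural in $M$ exists if and only if $\mathrm{ch}_1(X),\dots,\mathrm{ch}_{d+1}(X)$ vanish in $H^\bullet(X,\mathbb C)$. The $d$-th homotopy group of the space of such CDO is the group of closed $(d+1)$-forms on $X$.*

The description of automorphisms by closed 2-forms in [GMS], [KV3] corresponds to the case $d=1$, $i=2$.

**(0.4)** The proofs do not use changes of variables in free fields. We first prove a Hochschild–Kostant–Rosenberg theorem for chiral algebras in any dimension (Section 1). It shows that, for degree reasons, the quantization of $G$ is a linear problem with a single obstruction (Section 2). The obstruction is natural, hence a polynomial in Chern classes (Section 3). Finally, on a family of maps $\gamma:M\to X$ it integrates to the first Chern class of $\det R\Gamma(M,\gamma^*T_X)$, and Riemann–Roch determines the polynomial (Section 4). This is the sense in which the anomaly is determinantal. We do not compare it directly with the class defined in [He] on the derived loop space.

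Explicit models of higher chiral algebras on $\mathbb A^d$, with free field examples, were given in [FGY], [GWW]. The class $\mathrm{Td}\cdot\mathrm{ch}$ is the one expected in physics. It also governs the central extensions of higher Kac–Moody and Virasoro algebras [FHK], [GWW], [GW]. Williams [W] found the obstruction $\mathrm{ch}_{d+1}(X)$ for the analytic Batalin–Vilkovisky quantization of the $\sigma$-model on $\mathbb C^d$. On curves, the deformation complex of Section 1 is due to Tamarkin [T] and was studied in [BDHKV], [BN]. The invariant theory in (3.2) follows Gelfand and Fuks [F]. The use of the diagonal in (4.2) goes back to Toledo and Tong [TT].

## 1. Deformations of commutative chiral algebras.

**(1.1) Conventions.** The ground field is $\mathbb C$. Varieties are smooth, connected and separated. Derived categories are stable $\infty$-categories.

We work over an affine base $B$ of finite type, and $M\to B$ is smooth and separated of relative dimension $d\geq 1$. Products, forms and $\mathcal D$-modules are relative to $B$. Put $\omega_M=\Omega^d_M$, and let $D(M)$ be the derived category of quasi-coherent right $\mathcal D$-modules. A left module $F$ is identified with $F\otimes\omega_M[d]\in D(M)$. The tensor product on $D(M)$ is the $!$-product, with unit $\mathbf 1=\omega_M[d]$.

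In Sections 1 and 2 the base, the target and the modules may be super, while $M\to B$ and all operations are even. This is needed only in (2.5).

**(1.2) Reminder on chiral algebras.** Let $\Delta:M\to M^n$ be the diagonal and $j$ the embedding of the locus of distinct points. For $V,W\in D(M)$ put
$$P_n^*(V;W)=\mathrm{RHom}(V^{\boxtimes n},\Delta_*W),\qquad P_n^{ch}(V;W)=\mathrm{RHom}(j_*j^*V^{\boxtimes n},\Delta_*W).$$
These are the operations of the two tensor structures on $\mathcal D$-modules on the Ran space [FG]. Their construction uses only base change and Kashiwara's equivalence, and is the same over $B$.

A *chiral algebra* is an object $V$ with a Lie algebra structure on $V[-1]$ with respect to $P^{ch}$. Thus its operations are symmetric of degree 1. The restriction $P^{ch}\to P^*$ gives the underlying Lie\* algebra. By [FG], chiral algebras are equivalent to factorization algebras.

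Let $L$ be the operad of Lie algebras with a symmetric bracket of degree 1. For a finite set $I$, the space $L(I)$ lies in degree $|I|-1$. For a partition $\Pi$ of $\{1,\dots,n\}$, let $\Delta_\Pi$ be the corresponding diagonal embedding. The following fact is standard, cf. [Ge].

**(1.2.1) Lemma.** *The object $j_*j^*\mathbf 1$ on $M^n$ has a finite equivariant filtration with quotients*
$$\bigoplus_{|\Pi|=m}\Delta_{\Pi*}\mathbf 1\otimes\bigotimes_{I\in\Pi}L(I)^*,\qquad 1\le m\le n,$$
*the piece $m=n$ being a subobject. The residue along $z_i=z_k$ preserves the filtration. On the quotients it is dual to the substitution of the bracket $[i,k]$, and it vanishes if $\Pi$ separates $i$ from $k$.*

*Proof:* We have $j_*j^*\mathbf 1=\bigotimes_{i<k}\mathrm{Cone}(\Delta_{ik*}\mathbf 1\to\mathbf 1)$. This is a total complex indexed by the graphs on $n$ vertices. A graph with $l$ edges and with components $\Pi$ contributes $\Delta_{\Pi*}\mathbf 1[l]$. Filter by the number of components. The complex of connected graphs on $I$ computes the top component of the Orlik–Solomon algebra of the braid arrangement, which is $L(I)^*$. The residue selects the graphs containing the edge $ik$ and contracts this edge. ∎

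**(1.3) Pure objects.** Call a graded object $G=\bigoplus_{k\ge0}G_k$ *pure* if each $G_k$ is an $\mathcal O_M$-flat left $\mathcal D$-module placed in degree $(d-1)k$. We call $k$ the *order*. An operation has *weight* $w$ if it lowers the total order by $w$.

For pure $G,W$, the weight $w$ part of $P^*_n(G;W)$ has cohomology in degrees at least
$$e(n,w)=d(n-1)-(d-1)w.$$
In degree $e(n,w)$ one finds the *ordinary* $*$-operations, that is, morphisms of $\mathcal D$-modules. By (1.2.1), $P^{ch}_n(G;W)$ has a filtration whose $m$-th quotient consists of $m$-ary $*$-operations on tensor powers of $G$. This quotient starts in degree $e(m,w)+n-m$.

Take $w=0$. Then $P_n^{ch}$ has no cohomology below degree $n-1$. Hence a graded chiral algebra structure on a pure object is just a binary operation satisfying the Jacobi identity, and no higher homotopies are needed. The same holds for modules and morphisms.

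In particular, let $G$ be a pure commutative algebra, possibly without unit. It is functorially a chiral algebra, with the operation
$$\mu:\ j_*j^*(G\boxtimes G)\xrightarrow{\ \mathrm{Res}\ }\Delta_*(G\otimes G)[1]\longrightarrow\Delta_*G[1].$$
The Jacobi identity follows from the one in $L(3)$. The underlying Lie\* algebra is canonically abelian, because $\mu$ vanishes on $G\boxtimes G$ and $P_n^*$ starts in degree $d(n-1)$.

**(1.4) The deformation complex.** Let $W$ be a pure $G$-module. Denote by
$$\mathfrak D_w(G,W)=\prod_{n\ge1}P_n^{ch}(G;W)_w^{S_n}$$
the weight $w$ part of the Chevalley complex of the chiral algebra $G$. It is complete for the filtration by arity. The first differential of the associated spectral sequence is
$$d_1\phi=\sum_{i<k}\pm\,\phi(\mu(a_i,a_k),\dots)+\sum_i\pm\,\mu(a_i,\phi(\dots)).\tag{1.4.1}$$
For $W=G$ these complexes form a dg Lie algebra graded by weight.

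Restriction to $*$-operations maps $\mathfrak D_w(G,W)$ to the Chevalley complex of an abelian Lie\* algebra, which is $\prod_n P_n^*(G;W)^{S_n}_w$. Pass to cohomology and discard the higher Ext groups. This attaches to each class its *symbol*, a symmetric ordinary $*$-operation. For $W=G$ the symbol preserves Lie brackets, since the higher Ext groups form an ideal.

Let $\mathrm{Pol}^n_w(G,W)$ be the space of symmetric ordinary $n$-ary $*$-operations of weight $w$ which are derivations in each argument. Put $G^+=\mathbf 1\oplus G$. Call $G$ *regular* if the cotangent complex of $G^+$ over $\mathcal O_M$ reduces to the module of differentials $\Omega$, and $\Omega$ is a projective graded $G^+[\mathcal D]$-module.

**(1.4.2) Theorem.** *Let $M$ be affine and $G$ regular. The symbol is an isomorphism*
$$H^\bullet\,\mathfrak D_w(G,W)\ \xrightarrow{\ \sim\ }\ \bigoplus_{n\ge1}\mathrm{Pol}^n_w(G,W)[-e(n,w)].$$

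*Proof:* **Step 1.** Suppose $G=\mathrm{Sym}^{>0}(N)$ with $N$ a free pure $\mathcal D$-module. We show that the restriction
$$\mathfrak D_w(G,W)\longrightarrow\prod_nP_n^*(N;W)^{S_n}_w\tag{1.4.3}$$
is an isomorphism on the $E_2$ terms, hence a quasi-isomorphism.

All tensor powers of $G$, and their external products, are projective $\mathcal D$-modules. So the $m$-th quotient of $P_n^{ch}(G;W)_w$ has cohomology only in degree $e(m,w)+n-m$. This number is nondecreasing in $m$. A connecting map would lower $m$ and raise the degree, so all connecting maps vanish.

Filter the complex $(E_1,d_1)$ by the total polynomial degree of the arguments in $N$. This filtration is complete. Its quotients have finite length, and only the first sum in (1.4.1) acts on them. Filter these quotients further by $m$. By (1.2.1) we obtain the homogeneous components of the complexes
$$\mathrm{Hom}(\mathrm{Har}(G)^{\boxtimes m},\Delta_*W)^{S_m},\qquad \mathrm{Har}(G)=\bigoplus_k\bigl(G^{\otimes k}\otimes L(k)^*\bigr)_{S_k}.$$
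Here $\mathrm{Har}(G)$ is the Harrison complex. As $G$ is free, $N\to\mathrm{Har}(G)$ is a quasi-isomorphism. In each polynomial degree it is a map of bounded complexes of projective modules, hence a homotopy equivalence. This proves the claim.

**Step 2.** For the same $G$, we show that symbols are polyderivations. By Step 1, a class of degree $e=e(n,w)$ has a leading term $\phi\in H^e(P_n^{ch})$ with $d_1\phi=0$. Its symbol $\bar\phi$ is the restriction of $\phi$ to $G^{\boxtimes n}$.

Restrict the equation $d_1\phi=0$ to $j'_*j'^*G^{\boxtimes(n+1)}$, where $j'$ embeds the complement of the single diagonal $z_1=z_2$. A term of (1.4.1) survives only if its residue involves this diagonal. There are three such terms, and their sum is $\lambda\circ\mathrm{Res}_{12}$, where
$$\lambda=\bar\phi(a_1a_2,\dots)-a_1\bar\phi(a_2,\dots)\mp a_2\bar\phi(a_1,\dots).$$
The kernel of composition with $\mathrm{Res}_{12}$ is the image of $H^e(P^*_{n+1})$. This group is zero because $e<e(n+1,w)$. So $\lambda=0$.

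Polyderivations of a free algebra are freely determined by their restrictions to $N$. Together with (1.4.3), this proves the theorem for free $G$.

**Step 3.** In general, choose a simplicial resolution $G_\bullet\to G$ by algebras as in Step 1. The functors $P_n^{ch}(-;W)$ take geometric realizations to totalizations. Therefore $\mathfrak D_w(G,W)=\mathrm{Tot}\,\mathfrak D_w(G_\bullet,W)$, and these complexes are uniformly bounded below.

By Step 2, the first term of the resulting spectral sequence is formed by the cosimplicial spaces
$$\mathrm{Pol}^n_w(G_\bullet,W)=\mathrm{Hom}_{(G^+)^{\boxtimes n}[\mathcal D]}(\Omega_\bullet^{\boxtimes n},\Delta_*W)_w^{S_n},\qquad \Omega_\bullet=G^+\otimes_{G_\bullet^+}\Omega_{G_\bullet^+}.$$
By regularity, $\Omega_\bullet$ is a projective resolution of the projective module $\Omega$. So $\Omega_\bullet\to\Omega$ is a simplicial homotopy equivalence. Hence the second term is $\mathrm{Pol}_w(G,W)$, in cosimplicial degree 0. The resulting isomorphism is induced by restriction along the surjection $G_0\to G$, and so it is the symbol. ∎

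## 2. Chiral differential operators and the variational complex.

**(2.1) The classical algebra.** A *triple* $(B,M,X)$ consists of $B$ and two smooth affine $B$-schemes $M$, $X$, with $M$ of relative dimension $d$. A morphism of triples consists of a map $B'\to B$ and open embeddings $M'\subset M_{B'}$, $X'\subset X_{B'}$. Let $\mathsf B$ be the category of triples.

For a triple, let $J\to M\times X$ be the scheme of infinite jets of maps $M\to X$, and put $A=\mathcal O(J)$. The module $\Omega_A$ of differentials over $M$ is the $A[\mathcal D]$-module induced from $A\otimes\Omega^1_X$. Its dual is the right module $\Theta=(A\otimes T_X)\otimes_{\mathcal O_M}\mathcal D$, the Lie\* algebroid of evolutionary vector fields [BD, 1.4]. Put
$$G=\mathrm{Sym}_A(\Theta[1]).$$
As a left module, $\Theta[1]$ lies in degree $d-1$. So $G$ is pure, with $G_0=A$ and $G_1=\Theta[1]$. It is the jet algebra of a smooth graded scheme over $M$, hence regular.

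The bracket of $\Theta$ and its action on $A$ extend by the Leibniz rule to $\pi\in\mathrm{Pol}^2_1(G,G)$. This element has degree $e(2,1)=1$ and satisfies $[\pi,\pi]=0$.

**(2.2) The variational complex.** The de Rham complex $\Omega^\bullet_J$ is the total complex of the variational bicomplex $\Omega^{p,n}=\Omega^p_M\otimes\Lambda^n_A\Omega_A$. Put
$$\mathcal C=\bigoplus_{n\ge1}\Omega^{\bullet,n},\qquad \mathcal H=\Omega_J^\bullet/\mathcal C,\qquad \mathcal F^n=\Omega^{d,n}/d_h\Omega^{d-1,n}\quad(n\ge1),$$
where $d_h$ is the horizontal differential. In particular $\mathcal F^1=\omega_M\otimes A\otimes\Omega_X^1$.

For $n\ge1$, the $\mathcal D$-module $\Lambda^n_A\Omega_A$ is a direct summand of an induced one. So the projection $\mathcal C\to\mathcal F^\bullet[-d]$ is a quasi-isomorphism, where $\mathcal F^n$ is placed in degree $n$. The complex $\mathcal H$ vanishes above degree $d$. Hence pullback of forms defines $\tau:\Omega^{\ge d+1}_{M\times X}\to\mathcal C$.

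**(2.2.1) Lemma.** *Let $w\geq 1$. We have $\mathrm{Pol}^n_w(G,G)=0$ for $n<w$, and $\mathrm{Pol}^w_w(G,G)=\mathcal F^w$. The operator $[\pi,-]$ is the differential of $\mathcal F^\bullet$.*

*Proof:* A polyderivation is determined by its values on $G_0$ and $G_1$. This gives the vanishing. For $n=w$ only the values on $G_1^{\boxtimes w}$ can be nonzero. They form an arbitrary skew-symmetric $A$-multilinear $*$-operation from $\Theta$ to $A$. By duality, such operations are the elements of $(\omega_M\otimes\Lambda_A^w\Omega_A)\otimes_{\mathcal D}\mathcal O_M=\mathcal F^w$. Evaluated on $G_1^{\boxtimes(w+1)}$, the bracket with $\pi$ is Cartan's formula for the exterior derivative. ∎

**(2.3) Definition of CDO.** A *diagram* is a functor $\mathsf I\to\mathsf B$ from a small category. A chiral algebra on $\mathsf I$ is a collection of chiral algebras $V_i$ on the $M_i$, with coherent morphisms $V_i|_{M_{i'}}\to V_{i'}$ for $i'\to i$. The algebras $G_i$ form a graded chiral algebra on any diagram. We write $R\Gamma(\mathsf I,-)$ for the homotopy limit of a presheaf on $\mathsf I$, and $H^\bullet(\mathsf I,-)$ for its cohomology.

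Consider filtered chiral algebras $F_0V\to F_1V\to\cdots$ with an isomorphism $\mathrm{gr}\,V\simeq G$. By homotopy transfer, they form the Maurer–Cartan space of the positive weight part of the deformation complex of $G$. The weight one component of a Maurer–Cartan element has a class in $H^1(\mathfrak D_1)=\mathrm{Pol}_1^2$. This class is the bracket induced on $\mathrm{gr}\,V$.

**(2.3.1) Definition.** *A CDO on $\mathsf I$ is a filtered chiral algebra $V$ on $\mathsf I$, with an isomorphism $\mathrm{gr}\,V\simeq G$, such that the induced bracket is $\pi$. For varieties $M,X$, a CDO on $X$ over $M$ is a CDO on the diagram of pairs of affine open subsets of $M$ and $X$.*

In the latter case each $F_kV$ satisfies descent on $M$ and on $X$, because the $G_k$ do. Chiral operations are local on $M$. So we get a sheaf on $X$ of chiral algebras on $M$. For this diagram $H^\bullet(\mathsf I,\mathcal C)=H^\bullet(M\times X,\mathcal C)$.

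**(2.4) The obstruction.**

**(2.4.1) Theorem.** *There is a canonical cocycle $\kappa$ of degree $2d+2$ in $R\Gamma(\mathsf B,\mathcal C)$ with the following property. For every diagram $\mathsf I$, the space of CDO on $\mathsf I$ is the space of null-homotopies of $\kappa|_{\mathsf I}$.*

*Proof:* For $i\in\mathsf I$, let $\mathfrak D(i)$ be the positive weight part of the deformation complex of $G$ on the diagram $\mathsf I/i$. This is a presheaf of dg Lie algebras on $\mathsf I$, and we choose a strict model for it. The space of CDO on $\mathsf I$ is the homotopy limit of the spaces of CDO on the $\mathsf I/i$.

As a complex, $\mathfrak D(i)$ is the homotopy limit of $\mathfrak D(G_{i'}|_{M_{i''}},G_{i''})$ over the arrows $i''\to i'$ of $\mathsf I/i$. Polyderivations extend uniquely to localizations. So, by (1.4.2), this complex is independent of $i'$ up to quasi-isomorphism. Since $\mathsf I/i$ has a final object, $\mathfrak D(i)\simeq\mathfrak D(G_i,G_i)$. In particular, the presheaf $\mathfrak D$ for $\mathsf I$ is quasi-isomorphic to the restriction of the one for $\mathsf B$.

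By (1.4.2) and (2.2.1), the cohomology of $\mathfrak D_w$ is
$$H^{w+dr}(\mathfrak D_w)=\mathrm{Pol}_w^{w+1+r},\qquad r\ge-1.\tag{2.4.2}$$

The canonical truncations of the $\mathfrak D_w$ in degrees $\le w$ form a dg Lie subalgebra. Since $w\ge1$, the inclusion is bijective on $H^{\le1}$ and injective on $H^2$. By induction on the weight, it induces an equivalence of Maurer–Cartan spaces. Truncating also in degrees $\ge w-d$, we get a quasi-isomorphic quotient $\mathfrak g$, with $\mathfrak g_w$ concentrated in degrees $[w-d,w]$.

Let $\mathfrak f_w\subset\mathfrak g_w$ be its lowest cohomology $\mathcal F^w$, placed in degree $w-d$. Let $\mathfrak h_w$ be its highest cohomology, placed in degree $w$. For degree reasons:

- $\mathfrak f$ is an abelian dg ideal of $\mathfrak g$;
- the action of $\mathfrak g$ on $\mathfrak f$ factors through $\mathfrak h$;
- $\mathfrak g/\mathfrak f\to\mathfrak h$ is a quasi-isomorphism, by (2.4.2).

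The Maurer–Cartan space of $\mathfrak h$ is discrete, and $\pi$ is a global section of it. Let $\mathfrak f_\pi$ be $\mathfrak f$ with the differential $[\pi,-]$. By (2.2.1), $\mathfrak f_\pi=\mathcal F^\bullet[d]\simeq\mathcal C[2d]$.

Let $\Omega_\bullet$ now denote the polynomial forms on simplices, and complete all tensor products by weight. Let $Y$ be the simplicial presheaf of elements $x\in(\mathfrak g\otimes\Omega_\bullet)^1$ which lie over $\pi$ and satisfy the Maurer–Cartan equation modulo $\mathfrak f$. Then $Y$ is a principal bundle under the contractible group $(\mathfrak f\otimes\Omega_\bullet)^1$. Its base is the component over $\pi$ of the Maurer–Cartan space of $\mathfrak g/\mathfrak f$, which is contractible [Hi]. So $Y$ is objectwise contractible.

By the Bianchi identity, the curvature $x\mapsto dx+\frac12[x,x]$ is a map
$$\kappa:Y\longrightarrow Z^2(\mathfrak f_\pi\otimes\Omega_\bullet).$$
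The target is the Eilenberg–MacLane space of $\mathfrak f_\pi[2]$. We have $\kappa(x+f)=\kappa(x)+d_\pi f$, where $d_\pi$ is the total differential of $\mathfrak f_\pi\otimes\Omega_\bullet$. So $\kappa$ is a Kan fibration. Its fibre over $0$ is the space of CDO. It remains to take the homotopy limit over $\mathsf I$. ∎

Let $\kappa_1\in H^{d+1}(\mathsf I,\mathcal F^1)$ be the weight one component of the class of $\kappa$. By construction, it is the image of $\pi$ under the connecting map of the triangle
$$\mathfrak f_1\longrightarrow\mathfrak g_1\longrightarrow\mathfrak h_1.\tag{2.4.3}$$

**(2.5) The chiral de Rham complex.** We now prove Theorem 0.2.3. An equivariant CDO is a CDO on the diagram of triples $(H^q,\,H^q\times M',\,H^q\times\Pi TU)$. Here $q\geq 0$, the subsets $M'\subset M$ and $U\subset X$ are affine open, and the simplicial structure is given by the action. By (2.4.1), it is enough to show that the $H$-modules $\mathcal F^n$ of the pairs $(M',\Pi TU)$ have no cohomology.

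An $H$-module is a graded superspace with an odd differential $Q$ of degree 1. If it lies in degrees $\ge0$ and is $Q$-acyclic, then it is injective and has no invariants. The modules $\mathcal F^n$ lie in degrees $\geq 0$.

Let $x^i$, $\psi^i=Qx^i$ be local coordinates on $\Pi TU$, and let $\delta$ be the vertical differential. Define an $A[\mathcal D]$-linear endomorphism $s$ of $\Omega_A$ by $s(Q\delta x^i)=\delta x^i$ and $s(\delta x^i)=0$. It is independent of the coordinates, and $[Q,s]=1$. Extended as a derivation, it satisfies $[Q,s]=n$ on $\mathcal F^n$. So $\mathcal F^n$ is acyclic for $n\ge1$, which proves the first assertion.

Each $F_k\Omega^{ch}_{M,X}$ has bounded cohomological amplitude, and so has a total complex with respect to $Q$. The total complex of $\Omega^{ch}_{M,X}$ is their colimit. The transpose of $s$ contracts $G_k$ for $k\geq 1$. Further, $G_0$ is the de Rham complex over $M$ of the jet scheme of $X$. This scheme is a tower of affine space bundles over $M\times X$. So $G_0$ is quasi-isomorphic to $\mathcal O_M\boxtimes\Omega_X^\bullet$. ∎

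For $d=1$, uniqueness identifies $\Omega^{ch}_{M,X}$ with the chiral algebra of [MSV].

## 3. Natural classes are Radon transforms.

**(3.1) Cohomology of all families.** From now on everything is even. Let $\mathsf B^{d,N}\subset\mathsf B$ consist of the triples with $X$ of relative dimension $N$.

Let $K_d$ be the group scheme of automorphisms of the pointed formal $d$-disk. Put $K=K_d\times K_N$ and $GL=GL_d\times GL_N$. Let $\mathfrak n$ be the Lie algebra of the pro-unipotent radical of $K$, and let $K^{(m)}$ be the quotient of $K$ formed by $m$-jets. By the *levels* of a representation we mean the weights of the scalars in $GL$, tangent vectors having level 1.

A rational representation $E$ of $K$ defines a quasi-coherent sheaf on every $M\times X$. Hence it defines a presheaf on $\mathsf B^{d,N}$, also denoted by $E$.

**(3.1.1) Proposition.** *If the levels of $E$ are bounded below, then*
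$$H^\bullet(\mathsf B^{d,N},E)=H^\bullet(K,E)=H^\bullet\bigl((\Lambda^\bullet\mathfrak n^*\otimes E)^{GL}\bigr).$$

*Proof:* For $m\geq 1$, let $\mathsf B_m$ be the category of triples in $\mathsf B^{d,N}$ equipped with a section $y$ of $M\times X$ over $B$, and with $m$-jets of exponential maps for $M$ and $X$ at $y$. A representation of $K$ defines a presheaf on $\mathsf B_m$, the fibre at $y$. So does a representation $E_0$ of $GL$.

The forgetful functor $\mathsf B_m\to\mathsf B^{d,N}$ has a right adjoint, namely base change to the affine scheme classifying the extra data. Therefore
$$R\Gamma(\mathsf B_1,E)=R\Gamma(\mathsf B^{d,N},E),\qquad R\Gamma(\mathsf B_m,E_0)=R\Gamma\bigl(\mathsf B^{d,N},\mathrm{Ind}_{GL}^{K^{(m)}}E_0\bigr).\tag{3.1.2}$$

For $b\in\mathsf B_m$, let $\Phi(b)\in\mathsf B_m$ be the deformation of $M$ and $X$ to the normal cones of $y$. Its base is $B\times\mathbb A^1$, with coordinate $t$. It is functorial in $b$ and $\mathbb G_m$-equivariant, with $t$ of level 1. Its fibre at $t=1$ is $b$.

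Pull back along the simplicial functor $\mathbb G_m^\bullet\times\Phi$, and then restrict to $t=1$. This factors the identity of $R\Gamma(\mathsf B_m,E)$ through the cohomology of the presheaf $b\mapsto E(\Phi(b))^{\mathbb G_m}$. The same is true for $E_0$. We draw two conclusions.

(a) *If the levels of $E$ are positive, then $R\Gamma(\mathsf B^{d,N},E)=0$.* Indeed, the levels of $E(\Phi(b))$ are then positive, so there are no invariants.

(b) *If the levels of $E_0$ are $>-m$, then $R\Gamma(\mathsf B_m,E_0)=E_0^{GL}$.* Indeed, $E_0(\Phi(b))=E_0(b)[t]$, and the invariants involve only powers $t^l$ with $l<m$. So the identity factors through the pullback along $\Phi$ modulo $t^m$. But modulo $t^m$, the exponential jets identify $\Phi(b)$ with the pair of tangent bundles at $y$. Hence restriction to the subcategory of pairs of vector bundles and linear maps is split injective. It is also split surjective, by the tangent bundle functor. The cohomology of this subcategory is that of the stack $BGL$, which is $E_0^{GL}$.

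Let the levels of $E_0$ be bounded below. For large $m$, the quotient $\mathrm{Ind}_{GL}^KE_0/\mathrm{Ind}_{GL}^{K^{(m)}}E_0$ has positive levels. So (a), (b) and (3.1.2) give $R\Gamma(\mathsf B^{d,N},\mathrm{Ind}^K_{GL}E_0)=E_0^{GL}$. Finally, the de Rham complex of the affine space $K/GL$ resolves $E$ by the modules $\mathrm{Ind}_{GL}^K(\Lambda^q\mathfrak n^*\otimes E)$. ∎

**(3.2) A computation of invariants.** Let $T=\mathbb C^d$, and let $U$ be a vector space with trivial action of $K_d$. The algebra of functions on based jets of maps to $U^*$ is
$$\mathcal S=\mathrm{Sym}\Bigl(\bigoplus_{r\ge1}S^rT\otimes U\Bigr).$$
The horizontal differential gives a map $U\to T^*\otimes\mathcal S$.

**(3.2.1) Lemma.** *Let $p\le d$.*

*(a) $H^q(K_d,\Lambda^pT^*)$ is zero for $q\ne p$, and for $q=p$ it is the space $R_p$ of polynomials in Chern classes.*

*(b) The map $\Lambda^p(T^*\oplus U)\to\Lambda^pT^*\otimes\mathcal S$ is an isomorphism on $K_d$-cohomology.*

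*Proof:* Here $\mathfrak n^*=\bigoplus_{r\ge1}S^{r+1}T\otimes T^*$. Let $a\in\mathfrak n^*\otimes T^*\otimes\mathrm{End}\,T$ be the tautological element with $r=1$. It represents the Atiyah class. Polynomials in the $\mathrm{tr}\,a^k$ and the map above give
$$R_q\otimes\Lambda^{p-q}U\longrightarrow(\Lambda^q\mathfrak n^*\otimes\Lambda^pT^*\otimes\mathcal S)^{GL_d}.\tag{3.2.2}$$
We claim that this map is bijective.

Invariants are spanned by complete contractions. Consider one involving $s$ generators of $\mathfrak n^*$ and $\mathcal S$, of levels $r_1,\dots,r_s\ge1$. Then $\sum r_i=p$. The $p$ skew indices of $\Lambda^pT^*$ must be contracted with $p$ different generators, because each generator is symmetric in its $T$-indices. So $p\le s$. It follows that all $r_i=1$, and that each generator receives exactly one skew index. The remaining indices of the $q$ factors from $\mathfrak n^*$ are contracted by a permutation. This gives a product of traces of powers of $a$, and proves surjectivity.

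For injectivity, restrict $a$ to the first $q$ coordinates of $T$, and the generators of $\mathcal S$ to the next $p-q$ coordinates. This reduces us to the case $p=q=d$, $U=0$. There it follows from the linear independence of the Chern numbers of $q$-folds.

The differential preserves the degree in $U$, so it vanishes on the spaces (3.2.2). The case $U=0$ gives (a). The general case then gives (b). ∎

**(3.3) The range of the Radon transform.** For a variety $X$, consider the diagram of all triples $(B,M,B\times X')$ with $X'\subset X$ affine open. Morphisms act on the factor $X'$ by inclusions. We define $H^\bullet_{nat}(X,-)$ as the cohomology of this diagram. A CDO on this diagram is called *natural in $M$*.

**(3.3.1) Proposition.** *The map $\tau$ is an isomorphism on the cohomology of this diagram, and on that of $\mathsf B^{d,N}$.*

*Proof:* By the Poincaré lemma, $\Omega^\bullet_{M\times X}\to\Omega^\bullet_J$ is a quasi-isomorphism. So it is enough to treat the maps $\Omega^p_{M\times X}\to\mathcal H^p=\Omega^p_M\otimes A$ for $p\le d$.

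For fixed $X'$, these come from $\mathcal O(X')$-linear maps of $K_d$-modules with levels bounded below. In étale coordinates on $X'$ they are the maps of (3.2.1)(b), tensored with the functions on $X'$. Now apply (3.1.1) with $N=0$.

On $\mathsf B^{d,N}$ they come from the maps of (3.2.1)(b) with $U=(\mathbb C^N)^*$, regarded as maps of $K$-modules. The levels are at least $-p$. Apply (3.1.1) and the Hochschild–Serre spectral sequence for $K_d\subset K$. ∎

The Chern classes of $M$ lie in the Hodge filtration, so they define a map $R_j\to H^{2j}(\mathsf B^{d,0},\Omega_M^{\ge j})$. Hence the cup product maps the left hand side of Theorem 0.3.1(a) to $H^i_{nat}(X,\Omega^{\geq d+1})$. This map comes from a morphism of complexes filtered by the degree of forms. By (3.1.1) and (3.2.1)(a), it is an isomorphism on the quotients. Together with (3.3.1), this proves Theorem 0.3.1(a).

The same argument, with (3.2.1)(a) applied to both $K_d$ and $K_N$, gives the following. Let $R_k'$ denote the polynomials of degree $k$ in the Chern classes of $X$.

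**(3.3.2) Corollary.** *Every class in $H^{2d+2}(\mathsf B^{d,N},\mathcal C)$ has the form $\tau(P)$, where*
$$P=\sum_{k=1}^{\min(N,d+1)}P_k,\qquad P_k\in R_{d+1-k}\otimes R'_k.$$

## 4. The anomaly.

**(4.1) Families of maps.** Let $M$ be a projective variety, $S$ a projective curve and $\gamma:M\times S\to X$ a morphism to a variety of dimension $N$. Put $E=\gamma^*T_X$. Let $p:M\times S\to S$ be the projection, and put $\mathbb T=Rp_*E$.

Cover $M\times S$ by finitely many affine open sets $M_a$. Choose them so that each lies over an affine open set $S_a\subset S$ and is mapped by $\gamma$ into an affine open set $X_a\subset X$. The triples $(S_a,M_a,S_a\times X_a)$ and their intersections form a diagram $\mathsf I$ in $\mathsf B^{d,N}$.

On this diagram, evaluation at the jet of $\gamma$ is a morphism $A\to\mathbf 1$. Together with the derivative $T_S\to E$ of $\gamma$ along $S$, it gives
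$$\mathcal C[d+1]\longrightarrow\mathcal F^1\longrightarrow\omega_M\otimes E^*\longrightarrow\omega_{M\times S}.$$
So a class $\xi\in H^{2d+2}(\mathsf B^{d,N},\mathcal C)$ defines a number $\langle\xi,\gamma\rangle\in H^{d+1}(M\times S,\omega_{M\times S})=\mathbb C$.

On forms coming from $M\times X$, the composite above is the pullback to $M\times S$. Therefore
$$\langle\tau(P),\gamma\rangle=\int_{M\times S}P(T_M,E).\tag{4.1.1}$$

**(4.1.2) Lemma.** *If $\langle\xi,\gamma\rangle=0$ for all $M,S,X,\gamma$, then $\xi=0$.*

*Proof:* Write $\xi=\tau(P)$ as in (3.3.2), and suppose $P\ne0$. Let $k$ be the least index with $P_k\ne0$. There are products of projective spaces $M_0$, $X_0$, of dimensions $d+1-k$ and $k$, such that $\int_{M_0\times X_0}P_k\ne0$.

Let $C$ be an elliptic curve, and choose a finite surjection $f:C^k\to X_0$. Take
$$M=M_0\times C^{k-1},\qquad S=C,\qquad X=X_0\times\mathbb A^{N-k}.$$
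Let $\gamma$ be the projection to $C^k$ followed by $(f,0)$. The terms $P_l$ with $l>k$ vanish on $X$. So (4.1.1) equals $\deg f\cdot\int_{M_0\times X_0}P_k$, which is nonzero. ∎

**(4.2) The obstruction and the determinant.**

**(4.2.1) Proposition.** *We have $\langle\kappa,\gamma\rangle=\epsilon\deg\det\mathbb T$, where the sign $\epsilon$ depends only on $d$.*

*Proof:* We work on the diagram $\mathsf I$. All signs below are fixed by conventions and depend only on $d$.

**Step 1.** Let $I$ be the kernel of $G\to A\to\mathbf 1$. It is regular, since $I^+=G$, and it acts by zero on $\mathbf 1$. The quotient $I/I^2$ has two components, of orders 0 and 1:
$$N_0=(E^*\otimes\omega_M)\otimes\mathcal D\,[d],\qquad N_1=E\otimes\mathcal D\,[1].$$
The order one part $\mathcal P$ of $I/I^3$ is an extension
$$0\to N_0\otimes N_1\to\mathcal P\to N_1\to0.$$
Let $u:N_1\to N_0\otimes N_1[1]$ be its class. The bracket $\pi$ induces $\pi_\gamma:N_0\boxtimes N_1\to\Delta_*\mathbf 1[1]$, given on the generators by the pairing of $E^*$ with $E$.

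We claim that the image of $\kappa_1$ in $H^{d+1}(M\times S,\omega_M\otimes E^*)=\mathrm{Hom}(N_1,\mathbf 1[2])$ is
$$\pm\,\Delta^!(\pi_\gamma)\circ u.\tag{4.2.2}$$

Use the morphism $\mathfrak D_1(G,G)\to\mathfrak D_1(I,\mathbf 1)$. By (2.4.3), the image of $\kappa_1$ is obtained by applying to $\pi_\gamma$ the connecting map between the two lowest cohomology presheaves of $\mathfrak D_1(I,\mathbf 1)$.

The powers of $I$ filter the chiral algebra $I$, and its action on $\mathbf 1$ is trivial. So the cochains vanishing on arguments of total filtration $\ge3$ form a complex $\mathfrak K$ which maps to $\mathfrak D_1(I,\mathbf 1)$. It involves only the arities 1 and 2:
$$\mathfrak K=\mathrm{fib}\bigl(\mathrm{RHom}(\mathcal P,\mathbf 1)\to P_2^{ch}(N_0,N_1;\mathbf 1)[1]\bigr),$$
the map being composition with $\mu$. Now $P_2^{ch}(N_0,N_1;\mathbf 1)$ is the fibre of
$$\Delta^!:P_2^*(N_0,N_1;\mathbf 1)\to\mathrm{RHom}(N_0\otimes N_1,\mathbf 1).$$
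Hence $\mathfrak K$ is the fibre product of $\mathrm{RHom}(\mathcal P,\mathbf 1)$ and $P_2^*(N_0,N_1;\mathbf 1)$ over $\mathrm{RHom}(N_0\otimes N_1,\mathbf 1)$. We get a triangle
$$\mathrm{RHom}(N_1,\mathbf 1)\longrightarrow\mathfrak K\longrightarrow P_2^*(N_0,N_1;\mathbf 1)$$
whose connecting map is $\phi\mapsto\pm\Delta^!(\phi)\circ u$.

On each object of $\mathsf I$, the outer terms are $\mathrm{Pol}^1_1(I,\mathbf 1)$ and $\mathrm{Pol}^2_1(I,\mathbf 1)$, in degrees $1-d$ and $1$. The map from $\mathfrak K$ preserves symbols. By (1.4.2), it identifies $\mathfrak K$ with the truncation of $\mathfrak D_1(I,\mathbf 1)$ in degrees $\le1$. This proves (4.2.2).

**Step 2.** Apply to (4.2.2) the de Rham direct image $p_*$, followed by the trace $p_*\mathbf 1\to\mathcal O_S$. We have $p_*N_1=\mathbb T[1]$, and $p_*N_0=\mathbb T^*$ by Serre duality. The operation $\pi_\gamma$ becomes the duality pairing. So (4.2.2) becomes, up to sign,
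$$\mathbb T\xrightarrow{\ u\ }p_*(N_0\otimes N_1)\longrightarrow\mathbb T^*\otimes\mathbb T[1]\xrightarrow{\ \mathrm{tr}\ }\mathcal O_S[1],\tag{4.2.3}$$
where the middle map comes from $\Delta_*\Delta^!\to\mathrm{id}$. The number $\langle\kappa,\gamma\rangle$ is the composite of (4.2.3) with $T_S\to\mathbb T$.

Let $\mathcal I$ be the ideal of the graph of $\gamma$ in $M\times S\times X$. As an $\mathcal O$-module, $\mathcal P[-1]$ contains $T_X/\mathcal I^2T_X$. This is the pullback of the first jet extension of $T_X$:
$$0\to E^*\otimes E\to T_X/\mathcal I^2T_X\to E\to0.$$
So on the generators $E$ of $N_1$, the class $u$ factors through the pullback $E\to\mathcal End(E)[1]$ of the Atiyah class of $T_X$.

On $\mathcal End(E)$, the middle map of (4.2.3) is the Gysin map of the diagonal for coherent sheaves. It is Serre dual to the cup product
$$Rp_*E\otimes Rp_*(E^*\otimes\omega_M[d])\to Rp_*(\mathcal End(E)\otimes\omega_M[d]).$$
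Therefore it is the action map $Rp_*\mathcal End(E)\to\mathcal End(\mathbb T)$.

The Atiyah class $T_X\otimes T_X\to T_X[1]$ is symmetric [K]. Hence the composite $T_S\to E\to\mathcal End(E)[1]$ is the Atiyah class of $E$ in the direction of $S$. Taking first jets along $S$ commutes with $Rp_*$. So the induced map $T_S\to\mathcal End(\mathbb T)[1]$ is the Atiyah class of $\mathbb T$. Its trace is $\pm c_1(\mathbb T)$. ∎

**(4.3) End of the proofs.** By Grothendieck–Riemann–Roch and (4.1.1),
$$\deg\det\mathbb T=\int_{M\times S}\mathrm{Td}(M)\,\mathrm{ch}(E)=\langle\tau(\alpha),\gamma\rangle.$$
So (4.2.1) and (4.1.2) give
$$[\kappa]=\epsilon\,\tau(\alpha)\quad\text{in }H^{2d+2}(\mathsf B^{d,N},\mathcal C).\tag{4.3.1}$$
Restrict this equality to the diagram of affine open subsets of $M$ and $X$. With (2.4.1), this proves Theorem 0.2.2.

We turn to Theorem 0.2.1. The composite of $\tau$ with $\mathcal C\to\Omega^\bullet_J\simeq\Omega^\bullet_{M\times X}$ is the inclusion of the Hodge filtration. So (i) implies (ii).

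Conversely, let $Z$ be a smooth compactification of $M\times X$ with a normal crossings boundary $D$. Extend the pullbacks of $T_M$ and $T_X$ to coherent sheaves on $Z$. Their Chern classes lift $\alpha$ to $H^{2d+2}(Z,\Omega_Z^{\ge d+1}(\log D))$. By Deligne [D], this group injects into $H^{2d+2}(M\times X,\mathbb C)$. So (ii) implies that $\alpha$ vanishes in $H^{2d+2}(M\times X,\Omega^{\ge d+1})$. Hence $\tau(\alpha)=0$, and a CDO exists.

Finally, restrict (4.3.1) to the diagram of (3.3). Under the isomorphism of Theorem 0.3.1(a), the obstruction has the components $\epsilon\,\mathrm{Td}_j\otimes\mathrm{ch}_{d+1-j}(X)$ for $0\le j\le d$. Each $\mathrm{Td}_j\in R_j$ is nonzero. By the compactification argument, $\mathrm{ch}_k(X)$ vanishes in $H^{2k}(X,\Omega^{\geq k}_X)$ if and only if it vanishes in $H^{2k}(X,\mathbb C)$. This gives the existence criterion in Theorem 0.3.1(b). By (2.4.1), the $d$-th homotopy group is $H^{d+1}_{nat}(X,\mathcal C)$. Only the summand $j=0$ contributes to it, and this summand is the space of closed $(d+1)$-forms. ∎

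**(4.4) Examples.**

(a) Let $M$ be $\mathbb A^d$ or an abelian variety. Then a CDO exists if and only if $\mathrm{ch}_{d+1}(X)=0$. For $X=\mathbb P^N$ this means $N\le d$.

(b) Let $M$ and $X$ be affine. Then $\mathcal H$ has no cohomology above degree $d$. So the isomorphism classes of CDO, if there are any, form a torsor under $H^{2d+1}(M\times X,\mathbb C)$. In particular the CDO on $\mathbb A^N$ over $\mathbb A^d$ is unique up to isomorphism.

(c) Let $c_1(M)=0$, so that $\mathrm{Td}_j(M)=0$ for odd $j$. If $d$ is even, every algebraic symplectic variety carries a CDO over $M$, because its odd Chern characters vanish. If $d$ is odd, every complete flag variety carries one, because its Chern characters of positive even degree vanish.
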